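\documentclass[11pt,a4paper]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}

\title{Nonexistence of pure $N$-solitons\\ for the quartic gKdV equation with arbitrary speeds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $\partial_t u+\partial_x(\partial_x^2u+u^4)=0$. Given $N\geq 2$ solitons with distinct speeds, exactly one solution converges to their sum in $H^1$ as $t\to-\infty$. We prove that this solution never converges to a sum of solitons with distinct speeds as $t\to+\infty$. Thus every collision is inelastic, whatever the number, speeds and positions of the solitons. This was conjectured by Martel and Merle. It was known for $N=2$, and for $N\geq 3$ only when all the speeds are close to each other.

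The proof expands the solution to all orders in exponential waves, which the solitons scatter into one another. Cancellations between these waves are excluded by two extremal arguments, and by locating the zeros of an analytic continuation of the Evans function.
\end{abstract}

\section{Introduction}

This paper is about collisions of solitons for the quartic generalized Korteweg--de Vries (gKdV) equation
\begin{equation}\label{gkdv}
\partial_t u+\partial_x(\partial_x^2u+u^4)=0,\qquad t,x\in\R .
\end{equation}
By Kenig, Ponce and Vega \cite{KPV}, \eqref{gkdv} is globally well-posed in $H^1(\R)$ and higher regularity persists. Conservation of $\int u^2$ and of $\int(\frac12u_x^2-\frac15u^5)$ bounds each solution in $H^1$. If $u$ is a solution, so is $\check u(t,x)=u(-t,-x)$. The solitons are the solutions $Q_c(x-ct-x_0)$, $c>0$, where
\begin{equation}\label{Q}
Q_c(y)=(10c)^{\frac13}e^{-\sqrt c\,y}\big(1+e^{-3\sqrt c\,y}\big)^{-\frac23}=Q_c(-y),\qquad Q_c''+Q_c^4=cQ_c,\qquad Q=Q_1 .
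\end{equation}

\begin{definition}
An $H^1$ solution $u$ of \eqref{gkdv} is an \emph{ingoing $N$-soliton} if, for some $c_1>\dots>c_N>0$ and $x_1,\dots,x_N\in\R$,
\begin{equation}\label{in}
\lim_{t\to-\infty}\Big\|u(t)-\sum_{j=1}^NQ_{c_j}(\cdot-c_jt-x_j)\Big\|_{H^1}=0 .
\end{equation}
It is an \emph{outgoing $N$-soliton} if $\check u$ is an ingoing $N$-soliton. A \emph{pure multi-soliton} is an ingoing $N$-soliton, $N\geq2$, which is also an outgoing $N^+$-soliton for some $N^+\geq1$.
\end{definition}

\subsection{Known results on multi-soliton solutions}

\noindent\emph{a. Integrable cases.} When $u^4$ is replaced by $u^2$ or $u^3$, explicit formulas give pure multi-solitons with any number of solitons and any distinct speeds (see Hirota \cite{Hi} and Miura \cite{Mi}).

\medskip
\noindent\emph{b. The quartic equation in one direction of time.} Sums of well-ordered, distant solitons are stable (Martel, Merle and Tsai \cite{MMT}). We shall use the following result.

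\medskip
\noindent\textbf{Existence and uniqueness of ingoing $N$-solitons (Martel \cite{Ma}).} \emph{For any $N\geq1$, $c_1>\dots>c_N>0$ and $x_1,\dots,x_N\in\R$, there is exactly one $H^1$ solution of \eqref{gkdv} satisfying \eqref{in}.}

\medskip
\noindent\emph{c. Collisions for the quartic equation.} Martel and Merle \cite{MM1} described the collision of two solitons for $c_2/c_1$ small. They proved that it leaves a nonzero defect, which they estimated from above and below. They treated $c_2/c_1$ close to $1$ in \cite{MM2}. Mu\~noz \cite{Mu} obtained inelasticity for general nonintegrable nonlinearities, for small solitons of very different sizes. These works are perturbative.

In \cite{MM3}, Martel and Merle detected inelasticity in the exponential tails of the solution. They excluded pure multi-solitons when
\begin{equation}\label{range}
\sum_{j=2}^N\Big(1-\frac{c_j}{c_1}\Big)^2<\frac1{16},
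\end{equation}
and conjectured that no condition on the speeds is needed. Recently, Liu and Yang \cite{LY} proved this conjecture for $N=2$. They point out two obstacles for $N\geq3$. The speeds at the other end of time are unknown, and different interactions may produce terms of the same order, which could cancel.

\subsection{Main results}

We prove the conjecture for all $N$.

\begin{theorem}[Nonexistence of pure multi-solitons]\label{TH1}
Let $N\geq2$, $c_1>\dots>c_N>0$ and $x_1,\dots,x_N\in\R$. The solution of \eqref{gkdv} satisfying \eqref{in} is not an outgoing $N^+$-soliton, for any $N^+\geq1$.
\end{theorem}

In \cite{MM1}, the trajectories of the solitons are arbitrary functions of time. Our second result covers that definition. It also shows that the defect does not vanish along a sequence of times.

\begin{theorem}[Arbitrary trajectories and persistence of the defect]\label{TH2}
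Let $N\geq2$ and $c_1>\dots>c_N>0$. Let $u$ be an $H^1$ solution of \eqref{gkdv} such that
\[
\lim_{t\to-\infty}\ \inf_{y\in\R^N}\Big\|u(t)-\sum_{j=1}^NQ_{c_j}(\cdot-y_j)\Big\|_{H^1}=0 .
\]
Let $n\geq1$, $d_1>\dots>d_n>0$, and set $e(t,y)=\|u(t)-\sum_{j=1}^nQ_{d_j}(\cdot-y_j)\|_{H^1}$. Then:
\begin{enumerate}
\item $\inf_{y\in\R^n}e(t,y)$ does not tend to $0$ as $t\to+\infty$.
\item There is $\delta>0$ such that $e(t,y)\geq\delta$ whenever $t\geq1/\delta$ and $y_j-y_{j+1}\geq1/\delta$ for all $j<n$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Remark 1.} The proof gives no value for $\delta$, so it does not replace the quantitative bounds of \cite{MM1,MM2} in their regimes. We do not prove that the defect is dispersive. As in the works above, the speeds at each end of time are distinct.

\medskip
\noindent\textbf{Remark 2.} We outline the argument. As $t\to-\infty$, the solution has an expansion in exponentials $e^{\lambda t}$ near each soliton. Away from the solitons, it is made of free waves $e^{\gamma x-\gamma^3t}$ and their products. Each soliton scatters the waves that reach it. If $u$ is pure, the waves outside the ingoing solitons must agree with those computed from $t=+\infty$.

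For $N\geq3$, a wave could be cancelled by the result of arbitrarily many scatterings and nonlinear interactions. We do not compute these terms, and look only at extremal ones. A nonreal frequency $\lambda$ of maximal argument would produce a nonreal zero of the continued Evans function, and there is none. So all frequencies are real, which forces $c_{N-1}\leq\frac43c_N$. A sign argument then shows that a slowly decaying wave crosses all the solitons to its left. This wave cannot be matched at $t=+\infty$.

The use of tails, and of the slowest interaction, comes from \cite{MM3}. Our study of the linearized equation builds on Pego and Weinstein \cite{PW1,PW2} and on \cite{LY}; details are given after Proposition \ref{SCAT}.

\medskip
Section 2 constructs the expansion. Section 3 justifies it and relates the two ends of time. Section 4 states the properties of the scattering by one soliton, and Section 5 proves the theorems. Two technical proofs are given in the appendices.

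\section{Construction of a formal $N$-soliton to all orders}

Fix $N\geq2$ and the parameters in \eqref{in}. Set
\[
\kappa_j=\sqrt{c_j},\quad y_j=x-c_jt-x_j,\quad R_j=Q_{c_j}(y_j),\quad \lambda_j(\gamma)=c_j\gamma-\gamma^3,
\]
and $S(w)=\partial_tw+\partial_x(\partial_x^2w+w^4)$. For $t\ll-1$, the soliton $R_j$ is on the left of $R_{j+1}$. Fix a smooth nondecreasing function $\chi$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$.

\subsection{The linearized equation around one soliton}

Let $\mathcal L_c=-\partial_y^2+c-4Q_c^3$. The function $e^{\lambda t}A(x-ct)$ solves the equation linearized at $Q_c(x-ct)$ if and only if
\begin{equation}\label{ode}
\lambda A=(\mathcal L_cA)' .
\end{equation}
We call \emph{roots} the three solutions $\gamma$ of $c\gamma-\gamma^3=\lambda$. If $\Re\lambda>0$, no root is imaginary. By continuity from large $\lambda$, two roots have positive real part and one has negative real part.

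Suppose that two roots differ by a real number $d\geq2\sqrt c$. Their half-sum $m$ satisfies $3m^2=c-d^2/4\leq0$, so the third root $-2m$ is imaginary, and so is $\lambda$. Now $Q_c^3$ is a power series in $e^{\mp3\sqrt c\,y}$ near $\pm\infty$. Hence, for $\Re\lambda\neq0$, the Frobenius method gives for each root $\gamma$ two solutions of \eqref{ode},
\begin{equation}\label{jost}
A^\pm_\gamma(y)=e^{\gamma y}\Big(1+\sum_{n\geq1}a_n^\pm e^{\mp3n\sqrt c\,y}\Big)\quad\text{near }\pm\infty .
\end{equation}
They form a basis at each end. For a double root, one adds a solution with leading term $ye^{\gamma y}$.

Let $\mathcal A$ be the algebra of smooth complex functions having, at each end $\pm\infty$, an asymptotic expansion $\sum_\gamma p^\pm_\gamma(y)e^{\gamma y}$ with polynomials $p_\gamma^\pm$. By this we mean that, for each $L$, only finitely many terms have $\pm\Re\gamma\geq-L$, and the remainder after these terms is $O(e^{-L|y|})$ with all its derivatives. The $\gamma$ with $p^\pm_\gamma\neq0$ are the \emph{exponents} at $\pm\infty$. The function is \emph{tempered} if they satisfy $\pm\Re\gamma\leq0$.

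\begin{lemma}[Resolution of the linear problem]\label{LIN}
{\rm (i)} If $\Re\lambda\neq0$, a solution of \eqref{ode} which decays exponentially at both ends is zero. The same holds for the nonlinearity $u^p$, for any real $p\in(1,5)$.

{\rm (ii)} Let $\Re\lambda>0$ and let $F\in\mathcal A$ be tempered. Then $\lambda A-(\mathcal L_cA)'=F$ has a unique tempered solution $A\in\mathcal A$. Its exponents at $\pm\infty$ have the form $\gamma\mp3n\sqrt c$, $n\geq0$, where $\gamma$ is an exponent of $F$ at $\pm\infty$ or a root with $\pm\Re\gamma<0$.
\end{lemma}

\begin{proof}
(i) Multiplying \eqref{ode} by $Q_c$ and by $\overline{\mathcal L_cA}$ gives $\int AQ_c=0$ and $\int\bar A\,\mathcal L_cA=0$. For $p<5$, $\mathcal L_c$ is coercive on $\{Q_c,Q_c'\}^\perp$ (Weinstein \cite{We}), and $\mathcal L_cQ_c'=0$. So $A$ is a multiple of $Q_c'$, and $\lambda A=0$.

(ii) The operator $\lambda-c\partial_y+\partial_y^3$ maps the space of functions $p(y)e^{\gamma y}$ onto itself. Thus there is a formal solution at $+\infty$ with exponents $\gamma-3n\sqrt c$, where $\gamma$ is an exponent of $F$. Truncate it at a large order $L$ and remove the error by integrating from $+\infty$. The result does not depend on $L$, since no nonzero solution of \eqref{ode} decays that fast. It is a solution with the given expansion. The same construction works at $-\infty$.

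In the three-dimensional affine space of solutions, those which are tempered at $+\infty$ therefore form a line, and those which are tempered at $-\infty$ form a plane. By (i), the line and the plane are transverse.
\end{proof}

\subsection{Admissible frequencies}

Let $\Lambda_1,\dots,\Lambda_N\subset\mathbb C$ be the smallest sets which contain $0$, are stable under addition, and satisfy the following \emph{transfer rule}:
\[
\lambda_j(\gamma)\in\Lambda_j,\quad i=j\pm1\in\{1,\dots,N\},\quad(c_i-c_j)\Re\gamma>0\quad\Longrightarrow\quad\lambda_i(\gamma)\in\Lambda_i .
\]
A transfer increases the real part, since $\lambda_i(\gamma)=\lambda_j(\gamma)+(c_i-c_j)\gamma$. The sets $\Lambda_j$ are invariant under conjugation.

\begin{lemma}\label{FREQ}
Nonzero elements of $\Lambda_j$ have positive real part, and only finitely many have real part below a given bound. Moreover, $|\lambda|\leq C(\Re\lambda)^2$ on $\Lambda_j$.
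\end{lemma}

\begin{proof}
Let $\delta=\kappa_N\min_j(c_j-c_{j+1})$. For $\gamma=a+ib$, we have $\Re\lambda_j(\gamma)=a(c_j-a^2+3b^2)$. If this is nonnegative and $a<0$, then $a\leq-\kappa_j$. Hence a transfer from $j$ to $j+1$ increases the real part by at least $\delta$. So does a transfer starting from $0$, for which $\gamma=\pm\kappa_j$.

Suppose that $\lambda\in\Lambda_j\setminus\{0\}$ is built with $n$ transfers in total. By induction on the construction,
\[
n+j\leq(N+1)\,\delta^{-1}\Re\lambda .
\]
Indeed, this holds after a transfer from $0$ and is preserved by sums. A transfer to $j-1$ leaves $n+j$ unchanged, and a transfer to $j+1$ increases it by $2$. Only finitely many elements are built with $n$ transfers, which proves the finiteness.

Roots satisfy $|\gamma|\leq C(1+|\lambda|^{1/2})$, so a transfer increases $|\lambda|^{1/2}$ by at most a constant. Since $|\lambda|^{1/2}$ is subadditive, $|\lambda|^{1/2}\leq Cn$.
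\end{proof}

\subsection{Matched series}

A \emph{$j$-series} is a formal sum $w=\sum_{\lambda\in\Lambda_j}e^{\lambda t}A_\lambda(t,y_j)$, where $A_\lambda$ is a polynomial in $t$ with coefficients in $\mathcal A$. Its \emph{frequencies} are the $\lambda$ with $A_\lambda\neq0$. Expanding the $A_\lambda$ at $\pm\infty$ gives the two \emph{tails} of $w$, which are formal sums
\[
\pi^\pm w=\sum_{\gamma,\omega}p_{\gamma,\omega}(t,x)\,e^{\gamma x+\omega t},\qquad\omega=\lambda-c_j\gamma,
\]
with polynomials $p_{\gamma,\omega}$. The pairs $(\gamma,\omega)$ with $p_{\gamma,\omega}\neq0$ are the \emph{exponents} of the tail. By Lemma \ref{FREQ}, $j$-series can be multiplied. The maps $\pi^\pm$ commute with products and derivatives. We write $[W]_+$, $[W]_0$ and $[W]_-$ for the parts of a tail $W$ where $\Re\gamma$ is positive, zero and negative.

A family $(w_1,\dots,w_N)$, where $w_j$ is a $j$-series, is \emph{matched} if
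\[
\pi^+w_j=\pi^-w_{j+1}\quad(1\leq j<N),\qquad\pi^-w_1=[\pi^-w_1]_+,\qquad\pi^+w_N=[\pi^+w_N]_- .
\]
Sums, products and derivatives of matched families are matched.

\begin{proposition}[Formal $N$-soliton]\label{FORMAL}
There is a matched family $(w_j)$, invariant under conjugation, such that $S(w_j)=0$ and the term of frequency $0$ in $w_j$ is $R_j$. Set
\[
W_0=\pi^-w_1,\qquad W_j=\pi^+w_j\quad(1\leq j\leq N).
\]
Then every exponent of $W_N$ satisfies
\begin{equation}\label{cube}
0<\Re\omega\leq|\Re\gamma|^3 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. Extension.} Let $h_1,\dots,h_N$ be series with tempered coefficients, all of whose frequencies have the same real part $\rho$. Assume that
\begin{itemize}
\item[(a)] $[\pi^+h_j]_0=[\pi^-h_{j+1}]_0$ for $j<N$, and $[\pi^-h_1]_0=[\pi^+h_N]_0=0$;
\item[(b)] the exponents of $\pi^\pm h_j$ satisfy $\omega+c_{j\pm1}\gamma\in\Lambda_{j\pm1}$ when $1\leq j\pm1\leq N$.
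\end{itemize}
With $h_0=h_{N+1}=0$, set
\[
\tilde h_j=h_j+\chi(-y_j)[\pi^+h_{j-1}]_-+\chi(y_j)[\pi^-h_{j+1}]_+ .
\]
By (b), this is a $j$-series, and the frequencies of $\tilde h_j-h_j$ have real part larger than $\rho$. By (a), the family $(\tilde h_j)$ is matched. By \eqref{Q} and the transfer rule, this construction applies to $h_j=R_j$ with $\rho=0$. It gives our first approximation $(w_j)$.

\emph{Step 2. Induction.} Let $\rho>0$ be the smallest real part of a frequency of the matched family $(S(w_j))$. Let $f_j$ be the part of $S(w_j)$ with $\Re\lambda=\rho$. For $j<N$, an exponent of $\pi^+f_j$ is an exponent of $\pi^-S(w_{j+1})$. Hence
\[
\Re(\omega+c_{j+1}\gamma)\geq\rho=\Re(\omega+c_j\gamma),
\]
that is, $\Re\gamma\leq0$. The same argument applies on the left. Thus the $f_j$ have tempered coefficients and satisfy (a) and (b).

By Lemma \ref{LIN} and descending induction on the degree in $t$, there is a unique $h_j$ with tempered coefficients and the same frequencies as $f_j$ such that
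\[
\partial_th_j+\partial_x(\partial_x^2h_j+4R_j^3h_j)=-f_j .
\]
The $h_j$ satisfy (b), by the description of the exponents in Lemma \ref{LIN} and the definition of the $\Lambda_j$. Next,
\[
(\partial_t+\partial_x^3)[\pi^\pm h_j]_0=-[\pi^\pm f_j]_0 .
\]
The operator $\partial_t+\partial_x^3$ is injective on such terms, because $\Re(\omega+\gamma^3)=\rho\neq0$. So the $h_j$ satisfy (a).

The family $(w_j+\tilde h_j)$ is matched, and all frequencies of $S(w_j+\tilde h_j)$ have real part larger than $\rho$. By Lemma \ref{FREQ}, $\rho\to\infty$ under iteration, so each coefficient is eventually constant. Every step commutes with conjugation.

\emph{Step 3. Proof of \eqref{cube}.} For an exponent of $W_N$, we have $\Re\omega=\Re\lambda+c_N|\Re\gamma|>0$, and only finitely many exponents have $\Re\omega$ below a given bound. If $\omega=-\gamma^3$, then \eqref{cube} follows from $\Re\gamma<0$. Otherwise, $S(W_N)=0$ shows that $(\gamma,\omega)$ is a sum of four exponents of $W_N$. Since \eqref{cube} is preserved by sums, we conclude by induction on $\Re\omega$.
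\end{proof}

\section{Comparison with the exact solution}

We start with a weighted estimate of Kato's type \cite{Ka}.

\begin{lemma}\label{KATO}
Let $L\geq0$, let $u$ be an $H^1$ solution of \eqref{gkdv}, and let $U\in C^1([t_0,t],H^3)$ be real. Assume that $|u|+|U|+|U_x|\leq B$. Then $z=u-U$ satisfies, with $C=C(L,B)$,
\[
\|e^{Lx}z(t)\|_{L^2}\leq e^{C(t-t_0)}\|e^{Lx}z(t_0)\|_{L^2}+\int_{t_0}^te^{C(t-\tau)}\|e^{Lx}S(U)(\tau)\|_{L^2}\,d\tau .
\]
\end{lemma}

\begin{proof}
Let $\psi=e^{2Lx}/(1+\varepsilon e^{2Lx})$, so that $\psi'\geq0$ and $\psi'+|\psi'''|\leq C_L\psi$. We have
\[
\frac d{dt}\int z^2\psi=-3\int z_x^2\psi'+\int z^2\psi'''+2\int\big((U+z)^4-U^4\big)(z\psi)_x-2\int S(U)z\psi .
\]
Integrating by parts each term $U^{4-i}z^iz_x\psi$ bounds the third integral by $C\int z^2\psi$. Apply Gronwall's lemma and let $\varepsilon\to0$.
\end{proof}

\subsection{Approximation as $t\to-\infty$}

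For $K>0$, let $w_j^K$ be the sum of the terms of $w_j$ with $\Re\lambda\leq K$. Let $v_j=\frac12(c_j+c_{j+1})$ and $\chi_j=\chi(x-v_jt)$ for $1\leq j<N$. Let $\chi_0=1$ and $\chi_N=0$. For $t\ll-1$, define the real function
\[
U_K=\sum_{j=1}^N(\chi_{j-1}-\chi_j)\,w_j^K .
\]

\begin{proposition}\label{APPROX}
Let $u$ satisfy \eqref{in} and let $L>0$. For all large enough $K$, there are $C$ and $T$ such that, for $t\leq T$,
\[
\|u(t)-U_K(t)\|_{H^2}+\|e^{Lx}(u(t)-U_K(t))\|_{L^2}\leq Ce^{Kt/3}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1. Size of the error.} We claim that, for $K\geq L^3$ and $t\to-\infty$,
\begin{equation}\label{error}
\Big\|U_K-\sum_jR_j\Big\|_{H^3}\to0,\qquad\|S(U_K)\|_{H^2}+\|e^{Lx}S(U_K)\|_{L^2}=O(e^{Kt/3}).
\end{equation}
Consider a term $e^{\lambda t}A_\lambda$ of $w_j$. For $j<N$, its exponents at $+\infty$ satisfy $(c_j-c_{j+1})\Re\gamma\leq\Re\lambda$, by matching. On the support of $\chi_{j-1}-\chi_j$, we have $y_j\leq\frac12(c_j-c_{j+1})|t|+C$. The left side is similar. So on this support, the term and its derivatives are $O(|t|^Ce^{t\Re\lambda/2})$. There is in addition exponential decay as $y_1\to-\infty$ if $j=1$, and as $y_N\to+\infty$ if $j=N$. This gives the first claim.

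The function $S(w_j^K)$ is a finite sum of derivatives of products of such terms, whose frequencies have a sum with real part larger than $K$. It is thus $O(|t|^Ce^{Kt/2})$ in $H^2$ on the same support.

In the strip $|x-v_jt|\leq1$, consider the terms of $W_j$ with $\Re(\omega+v_j\gamma)\leq K/2$. The numbers $\Re(\omega+c_j\gamma)$ and $\Re(\omega+c_{j+1}\gamma)$ are nonnegative, hence both at most $K$. So these terms appear in the expansions of both $w_j^K$ and $w_{j+1}^K$. It follows that $w_j^K-w_{j+1}^K=O(e^{Kt/2})$ in the strip, with all derivatives. The $H^2$ bound on $S(U_K)$ follows.

For the weighted bound, it remains to consider $x\geq0$, where $U_K=w_N^K$ and $x\leq y_N$. The exponents of $\pi^+S(w_N^K)$ are sums of exponents of $W_N$, so they satisfy \eqref{cube}. They also satisfy $\Re\omega\geq\Re\lambda>K\geq L^3$. Hence $\Re\gamma<-L$, and \eqref{error} is proved.

\emph{Step 2. An exact solution close to $U_K$.} We argue as in \cite{Ma}. Since $K$ is large, no coercivity is needed (compare \cite{Co}). Let $u_n$ be the solution with $u_n(-n)=U_K(-n)$, and let $z_n=u_n-U_K$. As long as $\|z_n\|_{H^2}\leq1$, the usual energy estimate gives
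\[
\frac d{dt}\|z_n\|_{H^2}\leq C_0\|z_n\|_{H^2}+\|S(U_K)\|_{H^2}.
\]
The constant $C_0$ depends only on a bound for $\|U_K\|_{H^3}$. By \eqref{error}, it is independent of $K$ for $t\leq T=T(K)$. The same is true of the constants in Lemma \ref{KATO}. Take $K/3$ larger than these constants, and decrease $T$ if necessary. A continuity argument and Lemma \ref{KATO} give
\[
\|z_n(t)\|_{H^2}+\|e^{Lx}z_n(t)\|_{L^2}\leq Ce^{Kt/3}\qquad(-n\leq t\leq T).
\]
For $m>n$, Lemma \ref{KATO} with $L=0$ gives $\|u_m(t)-u_n(t)\|_{L^2}\leq e^{C_1(t+n)}\|z_m(-n)\|_{L^2}$ with $C_1<K/3$. This tends to $0$ as $n\to\infty$. By interpolation, $u_n(t)$ converges in $H^1$. The limit is a solution which satisfies the required bounds, and hence \eqref{in}. By uniqueness \cite{Ma}, it is $u$.
\end{proof}

\subsection{Matching the two ends of time}

Suppose that $u$ is also an outgoing $N^+$-soliton, with $N^+\geq2$ and speeds $c_j^+$. We mark with a check the objects associated with the ingoing $N^+$-soliton $\check u$.

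\begin{proposition}\label{MATCH}
As formal sums, $W_N(t,x)=\check W_0(-t,-x)$ and $W_0(t,x)=\check W_{N^+}(-t,-x)$.
\end{proposition}

\begin{proof}
By symmetry, it suffices to prove the first identity. Let $L>0$ and let $W^L$ be the sum of the terms of $W_N$ with $|\Re\gamma|\leq L$. By \eqref{cube}, this sum is finite, and its exponents satisfy $\Re\omega\leq L^2|\Re\gamma|$. The exponents of $S(W^L)$ satisfy the same inequality. They also satisfy $\Re\gamma<-L$, since $S(W_N)=0$.

Take $K\geq L^3$ and $T$ as in Proposition \ref{APPROX}. Set $\nu=L^2+1$ and $U=\chi(x-\nu t)W^L$. For $t\geq T$, the functions $U$ and $U_x$ are bounded, and $\|e^{Lx}S(U)\|_{L^2}\leq Ce^{L\nu t}$. Moreover $e^{Lx}(U_K(T)-U(T))\in L^2$, so $e^{Lx}(u(T)-U(T))\in L^2$. By Lemma \ref{KATO},
\[
\|e^{Lx}(u(t)-U(t))\|_{L^2}\leq Ce^{C_Lt}\qquad(t\geq0).
\]
Let $v>\max(\nu,c_1^+)$, and consider $x=vt+y$, with $0\leq y\leq1$ and $t\to+\infty$. There,
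\[
u=W^L+O\big(e^{(C_L-Lv)t}\big)\quad\text{in }L^2_y(0,1).
\]
On the other hand, Proposition \ref{APPROX} for $\check u$ shows that $\check W_0(-t,-x)$ is an asymptotic expansion of $u$ in this strip, to every exponential order in $t$.

Distinct pairs $(\gamma,\omega)$ give distinct exponentials $e^{\gamma y+(\omega+v\gamma)t}$. By uniqueness of such expansions, $W^L$ and $\check W_0(-t,-x)$ have the same coefficient $p_{\gamma,\omega}$ whenever $\Re(\omega+v\gamma)>C_L-Lv$. Given any pair $(\gamma,\omega)$, choose first $L>|\Re\gamma|$ and then $v$ large.
\end{proof}

\section{Scattering of free waves by the solitons}

Let $\Sigma_j$ be the set of nonzero frequencies of $w_j$. For $0\leq j\leq N$, let
\[
\Gamma_j=\{\gamma:\ (\gamma,-\gamma^3)\text{ is an exponent of }W_j\}.
\]
Thus $\Gamma_{j-1}$ and $\Gamma_j$ list the free waves on the left and on the right of $R_j$. The \emph{amplitude} of $\gamma$ in $W_j$ is the polynomial $p_{\gamma,-\gamma^3}$. The construction and \eqref{Q} give the following two properties.
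\begin{itemize}
\item[(P1)] $\Re\gamma>0$ on $\Gamma_0$, and $\Re\gamma<0$ on $\Gamma_N$.
\item[(P2)] If $\gamma\in\Gamma_{j-1}\cup\Gamma_j$, then $\lambda_j(\gamma)\in\Sigma_j$, with two exceptions: $\kappa_j\in\Gamma_{j-1}$ and $-\kappa_j\in\Gamma_j$. These two waves are the tails of $R_j$. They are always present, with positive constant amplitudes.
\end{itemize}
Call $\lambda\in\Sigma_j$ \emph{primitive} if it is not a sum of two or more elements of $\Sigma_j$. By Lemma \ref{FREQ}, every element of $\Sigma_j$ is a sum of primitive ones. For primitive $\lambda$, the term $e^{\lambda t}A_\lambda$ of $w_j$ solves the linearized equation. Hence:
\begin{itemize}
\item[(P3)] If $\lambda\in\Sigma_j$ is primitive, the coefficient $A$ of the highest power of $t$ in $A_\lambda$ is a nonzero solution of \eqref{ode} with $c=c_j$. We call it the \emph{profile} of $\lambda$. At each end, at least one root is an exponent of $A$. A root which is an exponent of $A$ at $-\infty$ belongs to $\Gamma_{j-1}$, and one which is an exponent at $+\infty$ belongs to $\Gamma_j$.
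\end{itemize}

When $\Re\lambda\neq0$ and the roots are simple, define the connection matrix $M$ by
\[
A^-_\gamma=\sum_{\gamma'}M(\gamma',\gamma)A^+_{\gamma'} .
\]
Since two roots never differ by a nonzero multiple of $3\sqrt c$, a root $\gamma$ is an exponent of a solution at $\pm\infty$ exactly when that solution has a nonzero component on $A_\gamma^\pm$. Scaling reduces the study of $M$ to $c=1$.

\begin{proposition}[Connection coefficients]\label{SCAT}
Let $c=1$ and $\Re\lambda>0$.
\begin{itemize}
\item[\rm(i)] If $\gamma=a+ib$ is a root with $a>0$, $b\neq0$ and $3a^2-b^2>1$, then $M(\gamma,\gamma)\neq0$.
\item[\rm(ii)] If $\lambda>2/3^{3/2}$ and $-\mu$ is the negative root, then $A^+_{-\mu}$ is not a multiple of $A^-_{-\mu}$.
\item[\rm(iii)] If $0<\lambda\leq\sqrt3/8$ and the roots are $-\mu<0<s<\gamma$, then
\[
M(s,\gamma)>0,\qquad M(\gamma,\gamma)>0,\qquad M(s,s)M(\gamma,\gamma)-M(s,\gamma)M(\gamma,s)>0 .
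\]
\end{itemize}
\end{proposition}

The proof is in Appendix A. The function $M(\gamma,\gamma)$ is the analytic continuation of the Evans function of \cite{PW1,PW2}. The nonvanishing of $M(s,\gamma)$ is proved in \cite{MM3} in the range of (iii), and in \cite{LY} whenever the roots are real. Liu and Yang use a pairing with a reflected solution, a three-term recurrence and a comparison with a binomial series. These three devices also appear in Appendix A, where we need them for all powers $p\in(3,4]$ in order to count zeros.

\section{Proofs of the main results}

\subsection{Nonexistence of pure multi-solitons. Proof of Theorem \ref{TH1}}

Assume that $u$ is an outgoing $N^+$-soliton. If $N^+=1$, uniqueness \cite{Ma} shows that $u$ is a soliton, which contradicts \eqref{in}. So $N^+\geq2$, and $u$ and $\check u$ play symmetric roles. Let $c^+=c^+_{N^+}$ be the smallest outgoing speed. By Proposition \ref{MATCH}, $\Gamma_0=-\check\Gamma_{N^+}$. Hence (P2) for $\check u$ gives
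\begin{equation}\label{exit}
\gamma\in\Gamma_0\quad\Longrightarrow\quad\gamma^3-c^+\gamma\in\check\Sigma_{N^+}\cup\{0\}.
\end{equation}

\noindent\emph{Step 1. The set $\Gamma_0$ is finite.} For $\gamma\in\Gamma_0$, \eqref{exit} and (P1) give $\Re\gamma^3>0$, so $\Re\lambda_1(\gamma)\leq c_1|\gamma|$. By Lemma \ref{FREQ},
\[
|\gamma|^3-c_1|\gamma|\leq|\lambda_1(\gamma)|\leq C|\gamma|^2 .
\]
Thus $\Gamma_0$ is bounded, and it is finite by Lemma \ref{FREQ} again. Likewise, $\check\Gamma_0$ is finite.

\medskip
\noindent\emph{Step 2. All frequencies are real.} Let $\theta\in[0,\frac\pi2]$ be the supremum of $\arg\lambda$ over all the sets $\Sigma_j$ and $\check\Sigma_j$. These sets are invariant under conjugation, so we must prove that $\theta=0$. Assume that $\theta>0$. Exchanging $u$ and $\check u$ if needed, we have $\sup_{\Sigma_j}\arg=\theta$ for some $j$. Take the smallest such $j$.

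We claim that $\theta$ is attained at a primitive element of $\Sigma_j$. The argument of a sum is at most the largest argument of its terms. So if the claim fails, there are distinct primitive elements of $\Sigma_j$ whose arguments tend to $\theta$. By (P3), they have the form $\lambda_j(\gamma_n)$ with $\gamma_n\in\Gamma_{j-1}$, and $|\gamma_n|\to\infty$ by Lemma \ref{FREQ}. Step 1 gives $j>1$. But then $\lambda_{j-1}(\gamma_n)\in\Sigma_{j-1}$ for large $n$, and $\lambda_{j-1}(\gamma_n)/\lambda_j(\gamma_n)\to1$. This contradicts the choice of $j$.

Let $\lambda\in\Sigma_j$ be primitive with $\arg\lambda=\theta$, and let $A$ be its profile. Since $0<\theta<\frac\pi2$, no root lies on the real or the imaginary axis. By continuity from large $|\lambda|$, there is one root in each of the first, third and fourth quadrants. For a nonreal $\gamma=a+ib$,
\begin{equation}\label{arg}
\frac d{dc}\arg(c\gamma-\gamma^3)=\frac{2ab}{|c-\gamma^2|^2}.
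\end{equation}

No root with $ab>0$ belongs to $\Gamma_{j-1}$. Indeed, if $j>1$, (P2) and \eqref{arg} would give an element $\lambda_{j-1}(\gamma)$ of $\Sigma_{j-1}$ with argument larger than $\theta$. If $j=1$, we would have $a,b>0$ by (P1), and $\gamma^3-c^+\gamma\in\check\Sigma_{N^+}$ by \eqref{exit}. Then
\[
\tan\theta=\frac ba\cdot\frac{c_1-3a^2+b^2}{c_1-a^2+3b^2}<\frac ba<\frac ba\cdot\frac{3a^2-b^2-c^+}{a^2-3b^2-c^+}=\tan\arg(\gamma^3-c^+\gamma),
\]
because both denominators are positive. This again contradicts the definition of $\theta$.

By (P3), $A$ is therefore a multiple of $A^-_\gamma$, where $\gamma=a+ib$ is the root with $a>0>b$. Since $\Im\lambda=b(c_j-3a^2+b^2)>0$, we have $3a^2-b^2>c_j$. By Proposition \ref{SCAT}(i), $\gamma$ is an exponent of $A$ at $+\infty$, so $\gamma\in\Gamma_j$. If $j=N$, this contradicts (P1). If $j<N$, then $\lambda_{j+1}(\gamma)\in\Sigma_{j+1}$ has argument larger than $\theta$ by \eqref{arg}. Hence $\theta=0$.

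\medskip
From now on, we assume by symmetry that $c_N\leq c^+$. Then \eqref{exit} gives
\begin{equation}\label{gap}
\Gamma_0\cap(0,\kappa_N)=\emptyset .
\end{equation}
For $1\leq j<N$, the set $\Gamma_j$ is real, because $\lambda_j(\gamma)-\lambda_{j+1}(\gamma)=(c_j-c_{j+1})\gamma$. Each $\Sigma_j$ is nonempty, by (P2) applied to the tail of a neighboring soliton. Its minimum $m_j$ is primitive, and
\begin{equation}\label{mj}
m_j\leq\lambda_j(\kappa_{j+1})=\kappa_{j+1}(c_j-c_{j+1})\qquad(j<N).
\end{equation}

\noindent\emph{Step 3. The two slowest solitons have close speeds.} Let $A$ be the profile of $m_N$, and let $-\mu_N$ be the negative root. By (P1), $A$ is a multiple of $A^+_{-\mu_N}$. By Lemma \ref{LIN}(i), it does not decay at $-\infty$. Therefore
\begin{equation}\label{muN}
-\mu_N\in\Gamma_{N-1}.
\end{equation}
If $m_N>2(c_N/3)^{3/2}$, the other two roots are nonreal, so they are not in $\Gamma_{N-1}$. Then $A$ is a multiple of $A^-_{-\mu_N}$, which Proposition \ref{SCAT}(ii) forbids. Thus
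\[
m_N\leq2(c_N/3)^{3/2},\qquad\text{that is,}\qquad\mu_N\leq2\kappa_N/\sqrt3 .
\]
By \eqref{muN} and (P2), $\lambda_{N-1}(-\mu_N)\geq0$, so $\mu_N\geq\kappa_{N-1}$. Hence $r=\kappa_N/\kappa_{N-1}\geq\sqrt3/2$, and \eqref{mj} gives
\begin{equation}\label{small}
m_{N-1}\leq r(1-r^2)\kappa_{N-1}^3\leq\tfrac{\sqrt3}8\kappa_{N-1}^3 .
\end{equation}

\noindent\emph{Step 4. The slowest wave.} All the functions $\lambda_j$ are increasing on $(0,\kappa_N/\sqrt3]$. Let $s$ be the largest number in this interval such that
\[
\ell_j:=\lambda_j(s)\leq m_j\quad\text{for all }j .
\]
Note that $\ell_1>\dots>\ell_N>0$. Call $j$ \emph{critical} if $\ell_j=m_j$. A critical index exists, since $\lambda_N(\kappa_N/\sqrt3)\geq m_N$ by Step 3. For critical $j$, let $-\mu_j$ be the negative solution of $\lambda_j(\gamma)=\ell_j$. We claim that
\begin{equation}\label{noleft}
-\mu_j\notin\Gamma_{j-1}.
\end{equation}
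For $j=1$ this is (P1). Let $j>1$ and suppose that $-\mu_j\in\Gamma_{j-1}$. Since $\lambda_{j-1}(-\mu_j)<\ell_j<m_{j-1}$, (P2) gives $\mu_j=\kappa_{j-1}$. Then $\ell_j=\kappa_{j-1}(c_{j-1}-c_j)>m_{j-1}$ by \eqref{mj}, a contradiction.

By \eqref{muN} and \eqref{noleft}, $N$ is not critical. For $j<N$, \eqref{small} gives
\[
\ell_j\kappa_j^{-3}\leq\ell_{N-1}\kappa_{N-1}^{-3}\leq\sqrt3/8 .
\]
So the roots at frequency $\ell_j$ are $-\mu_j<0<s<\gamma_j$, and Proposition \ref{SCAT}(iii) applies. Let $q_j$ be the amplitude of $\gamma_j$ in $W_j$. We have $\lambda_{j+1}(\gamma_j)<\lambda_{j+1}(s)\leq m_{j+1}$. By (P2), either $q_j=0$, or $\gamma_j=\kappa_{j+1}$ and $q_j$ is a positive constant. Let $p_j$ be the amplitude of $s$ in $W_j$.

\medskip
\noindent\emph{Step 5. Conclusion.} We prove the following implication:
\[
j\text{ critical and }p_j\text{ a constant}\leq0\quad\Longrightarrow\quad p_{j-1}\text{ is a negative constant.}
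\]
Consider the term $e^{\ell_jt}A_{\ell_j}$ of $w_j$, and its profile $A$. By \eqref{noleft}, $A=\alpha A^-_s+\beta A^-_{\gamma_j}$ decays at $-\infty$. Let $p$ and $q$ be its components on $A^+_s$ and $A^+_{\gamma_j}$. By Lemma \ref{LIN}(i), $(p,q)\neq(0,0)$. Since $p_j$ and $q_j$ are constants, $A_{\ell_j}$ has degree $0$ in $t$. So $p,q,\alpha$ equal $p_j,q_j,p_{j-1}$, up to positive factors due to the translation $x_j$. In particular $p\leq0\leq q$. Solving for $\alpha$ and using Proposition \ref{SCAT}(iii),
\[
\alpha=\frac{M(\gamma_j,\gamma_j)\,p-M(s,\gamma_j)\,q}{M(s,s)M(\gamma_j,\gamma_j)-M(s,\gamma_j)M(\gamma_j,s)}<0 .
\]
This proves the implication. If $j>1$, it also follows from (P2) that $\ell_{j-1}\in\Sigma_{j-1}$, so that $j-1$ is critical.

Let $J<N$ be the largest critical index. Since $0<\ell_{J+1}<m_{J+1}$, (P2) gives $p_J=0$. By descending induction, $p_0<0$. Thus $s\in\Gamma_0$ and $0<s<\kappa_N$, which contradicts \eqref{gap}. \qed

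\subsection{Persistence of the defect. Proof of Theorem \ref{TH2}}

Fix $d_1>\dots>d_n>0$, and let $e(t,y)$ be defined as in the theorem for an arbitrary $H^1$ solution $u$. We use two known results.
\begin{itemize}
\item \emph{Stability} \cite[Theorem 1]{MMT}. There are $C,\sigma>0$ such that the following holds for $\alpha$ small and $L$ large. Assume that $e(t_0,y)\leq\alpha$ and $y_j-y_{j+1}>L$ for all $j<n$. Set $\eta=C(\alpha+e^{-\sigma L})$. Then there is $\rho(t)\in\R^n$ such that $e(t,\rho(t))\leq\eta$ for $t\geq t_0$, and $\dot\rho_j(t)$ has a limit in $[d_j-\eta,d_j+\eta]$.
\item \emph{Rigidity} (Friederich \cite{Fr}). For each $\beta>0$, there is $\alpha>0$ such that the following holds. Assume that $\sup_{t\geq0}\int_{x<\beta t-X}u^2(t)\to0$ as $X\to+\infty$. Assume also that for each $t\geq0$ there is $y$ with $e(t,y)\leq\alpha$ and $y_j-y_{j+1}\geq|\ln\alpha|$ for all $j<n$. Then $u$ is an outgoing $n$-soliton.
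\end{itemize}

\begin{lemma}\label{TRAJ}
Each of the following conditions implies that $u$ is an outgoing $n$-soliton.
\begin{itemize}
\item[\rm(a)] There are $t_m\to+\infty$ and $y^m\in\R^n$ with $e(t_m,y^m)\to0$ and $y^m_j-y^m_{j+1}\to+\infty$ for all $j<n$.
\item[\rm(b)] $\inf_ye(t,y)\to0$ as $t\to+\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Assume (a). The stability result applies at time $t_m$, with $\eta=\eta_m\to0$. For $\beta=d_n/2$ and $m$ large, it gives $\limsup_{t\to+\infty}\|u(t)\|_{L^2(x<\beta t)}\leq\eta_m$. So this limit is $0$. Together with the continuity of $u$ in $L^2$, this gives the first assumption of the rigidity result. The second one holds after a time translation, by stability with $m$ large. In Appendix B, we prove that (b) implies (a).
\end{proof}

Let $u$ be as in Theorem \ref{TH2}. By Lemma \ref{TRAJ}(b) applied to $\check u$, it is an ingoing $N$-soliton. If either conclusion of the theorem failed, Lemma \ref{TRAJ} would show that $u$ is an outgoing $n$-soliton. This contradicts Theorem \ref{TH1}. \qed

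\appendix

\section{Appendix -- Proof of Proposition \ref{SCAT}}

We let the power $p=k+1$ vary, with $2\leq k\leq3$. The quartic case is $k=3$. Set
\[
\zeta=\frac{e^{ky}}{1+e^{ky}},\qquad h=2(k+1)(k+2),\qquad V=h\,\zeta(1-\zeta).
\]
Then $V=pQ^{p-1}$ for the soliton of power $p$, and \eqref{ode} reads $A'''-A'+(VA)'+\lambda A=0$. We use the notation \eqref{jost}, with $3\sqrt c$ replaced by $k$. Throughout, $\lambda=\gamma-\gamma^3$ and
\[
q(m)=m^2+3\gamma m+3\gamma^2-1 .
\]
The zeros of $q$ are the numbers $\gamma'-\gamma$, where $\gamma'$ is one of the other two roots. For $m\geq2$, the equation $q(m)=0$ forces $\Re\gamma=-m/2$. So $A^-_\gamma$ is defined and holomorphic for $\Re\gamma>0$, and it is continuous in $(k,\gamma)$.

\subsection{The continued Evans function}

Let $\Omega=\{a+ib:\ a>0,\ 3a^2-b^2>1\}$. If another root $\gamma'$ has the same real part $a>0$ as $\gamma=a+ib$, then $\gamma^2+\gamma\gamma'+\gamma'^2=1$ gives $\gamma'=\bar\gamma$ and $3a^2-b^2=1$. By continuity from $\gamma=1$, the root $\gamma$ has strictly the largest real part when $\gamma\in\Omega$.

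For $\gamma\in\overline\Omega\setminus\{1/\sqrt3\}$, let $D(\gamma)$ be the coefficient of $e^{\gamma y}$ in the expansion of $A^-_\gamma$ at $+\infty$. It equals $M(\gamma,\gamma)$ when the latter is defined. For large $\gamma\in\overline\Omega$, the function $F=e^{-\gamma y}A^-_\gamma$ solves
\[
F(y)=1-\int_{-\infty}^y\sum_{\gamma'}\frac{\gamma'\,e^{(\gamma'-\gamma)(y-y')}}{3\gamma'^2-1}\,V(y')F(y')\,dy',
\]
where the sum is over the three roots. The kernel is $O(|\gamma|^{-1})$. Hence
\begin{equation}\label{infty}
D(\gamma)=1-\frac\gamma{3\gamma^2-1}\int VF\ \longrightarrow\ 1\quad\text{as }|\gamma|\to\infty\text{ in }\overline\Omega,\text{ uniformly in }k .
\end{equation}

Let $B=\gamma\int_{-\infty}^yA^-_\gamma$. Then $B\sim e^{\gamma y}$ at $-\infty$, and $B'''-B'+VB'+\lambda B=0$. With $\tilde B(y)=B(-y)$, the quantity $B'\tilde B''-B''\tilde B'-\lambda B\tilde B$ is independent of $y$. We call it $\gamma E(\gamma)$. Its value at $y=0$ shows that $E$ is holomorphic for $\Re\gamma>0$, real on the real axis, and continuous in $(k,\gamma)$. Its expansion at $+\infty$ gives
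\begin{equation}\label{ED}
E(\gamma)=(3\gamma^2-1)D(\gamma).
\end{equation}
At $\gamma=1/\sqrt3$, we have $B=(\alpha y+\beta)e^{\gamma y}+o(e^{-y})$ at $+\infty$, and the same computation gives
\begin{equation}\label{vertex}
E(1/\sqrt3)=\sqrt3\,\alpha .
\end{equation}

For real $\mu>1$, the other two roots associated with $\gamma=\mu$ have negative real part. Lemma \ref{LIN}(i) gives $D(\mu)\neq0$, and so $D(\mu)>0$ by \eqref{infty}.

Now let $\lambda>0$, with simple roots $\gamma_1,\gamma_2,-\mu$; here $\mu>1$. The Wronskian is constant, so $\det M=1$. Since $A^+_{-\mu}(y)=A^-_\mu(-y)$, the diagonal entry of $M^{-1}$ at $-\mu$ is $D(\mu)$. By Cramer's rule,
\begin{equation}\label{minor}
M(\gamma_1,\gamma_1)M(\gamma_2,\gamma_2)-M(\gamma_1,\gamma_2)M(\gamma_2,\gamma_1)=D(\mu)>0 .
\end{equation}
This is the last inequality in (iii). For $\gamma\in\partial\Omega\setminus\{1/\sqrt3\}$, the roots are $\gamma$, $\bar\gamma$ and $-\mu=-2\Re\gamma$, and $\lambda>0$. Then \eqref{minor} reads
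\begin{equation}\label{boundary}
|D(\gamma)|^2=|M(\bar\gamma,\gamma)|^2+D(\mu)>0 .
\end{equation}

\subsection{The recurrence and the proof of (ii)}

Write $B=e^{\gamma y}G(\zeta)$ and $\partial=k\zeta(1-\zeta)\frac d{d\zeta}$. Then
\begin{equation}\label{G}
k\frac d{d\zeta}\,q(\partial)G+h(\gamma+\partial)G=0 .
\end{equation}
The only finite singular points are $0$ and $1$. So $G=\sum_{n\geq0}g_n\zeta^n$ for $|\zeta|<1$, with $g_0=1$. With $m=kn$ and $g_{-1}=0$, \eqref{G} becomes
\begin{equation}\label{rec}
\begin{split}
(m+k)q(m+k)g_{n+1}={}&\big[m(m+k)(2m+k+3\gamma)-h(m+\gamma)\big]g_n\\
&-(m-k)(m-k-2)(m+2k+2)g_{n-1}.
\end{split}
\end{equation}
In particular, $g_1=-h\gamma/(kq(k))\neq0$. For $k=2$, we find $g_n=0$ for $n\geq2$. Hence
\begin{equation}\label{mkdv}
E(\gamma)=(3\gamma^2-1)(1+g_1)=(3\gamma^2-1)\Big(\frac{\gamma-1}{\gamma+1}\Big)^2\qquad(k=2).
\end{equation}

Let $k=3$ and suppose that (ii) fails. By reflection, $A^-_\mu$ is a multiple of $A^+_\mu$. For $\gamma=\mu$, the function $G$ is then holomorphic at $\zeta=1$, hence entire. For $n\geq2$, \eqref{rec} expresses $g_{n-1}$ in terms of $g_n$ and $g_{n+1}$, with bounded coefficients. Thus $|g_1|\leq C^n(|g_n|+|g_{n+1}|)\to0$. This contradicts $g_1\neq0$ and proves (ii).

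\subsection{Signs of the Taylor coefficients}

Let $2<k\leq3$, $1/\sqrt3\leq\gamma<1$ and $\varepsilon=1-\gamma$. Note that $g_1<0$ and $\varepsilon<\frac49$. For $n\geq1$, write $g_n=g_1e_nz_n$, where
\[
e_1=1,\qquad e_{n+1}=\frac{m-2}{m+k}\,e_n>0 .
\]
Then $z_1=1$, and \eqref{rec} becomes, with $Y=(m-k)(m+2k+2)$,
\begin{equation}\label{recz}
(m-2)q(m+k)(z_{n+1}-z_n)=mY(z_n-z_{n-1})+\varepsilon\big[2(k^2-1-3\gamma)-3m\varepsilon\big]z_n .
\end{equation}
We claim that
\begin{equation}\label{barrier}
z_{n+1}\geq\Big(1+\frac\varepsilon{m+k}\Big)z_n>0\qquad(n\geq1).
\end{equation}
For $n=1$, \eqref{recz} gives $q(2k)(z_2-1)=\varepsilon(2k+1+3\gamma)$. Since $q(2k)\leq2k(2k+1+3\gamma)$, the claim holds.

Let $n\geq2$, so that $m\geq2k\geq4$, and assume \eqref{barrier} at rank $n-1$. Then $z_n-z_{n-1}\geq\varepsilon z_n/(m+\varepsilon)$. By \eqref{recz}, it suffices to prove that the following quantity is nonnegative:
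\begin{multline*}
\frac{mY}{m+\varepsilon}+2(k^2-1-3\gamma)-3m\varepsilon-\frac{(m-2)q(m+k)}{m+k}\\
=(m-2)\Big[1-\frac{\varepsilon Y}{(m+\varepsilon)(m-2)}-\frac{3\gamma^2-1}{m+k}\Big].
\end{multline*}
We have $\frac Y{(m+\varepsilon)(m-2)}\leq\frac{2m+2}{m+\varepsilon}\leq\frac{10}{4+\varepsilon}$ and $m+k\geq6$. So the bracket is at least
\[
1-\frac{10\varepsilon}{4+\varepsilon}-\frac{3(1-\varepsilon)^2-1}6 .
\]
This function of $\varepsilon$ is decreasing on $[0,1-1/\sqrt3]$. At the right endpoint, the last term vanishes and $10\varepsilon<4+\varepsilon$. This proves \eqref{barrier}.

Consequently, $-g_n\geq C^{-1}n^{-1-2/k+\varepsilon/k}=C^{-1}n^{-1-(1+\gamma)/k}$. It follows that $-G'(\zeta)\geq C^{-1}(1-\zeta)^{(1+\gamma)/k-1}$ near $\zeta=1$, that is,
\begin{equation}\label{lower}
\gamma B-B'\geq C^{-1}e^{-y}\qquad\text{for large }y .
\end{equation}
For $\gamma>1/\sqrt3$, with roots $-\mu<0<s<\gamma$, we have $\mu>1$ and $k-\gamma>1$. Hence, at $+\infty$,
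\[
\gamma B-B'=\frac\gamma s(\gamma-s)M(s,\gamma)e^{sy}+o(e^{-y}).
\]
So \eqref{lower} gives $M(s,\gamma)>0$, which is the first inequality in (iii). For $\gamma=1/\sqrt3$, it gives $\alpha<0$ in \eqref{vertex}. Thus
\begin{equation}\label{Eneg}
E(1/\sqrt3)<0\qquad(2<k\leq3).
\end{equation}

\subsection{Positivity near $\gamma=1$ and end of the proof of (iii)}

Let $k=3$ and $1/\sqrt3<\gamma<1$. The function $G$ decreases from $1$ to $D(\gamma)$ on $(0,1)$, and $\partial G,\partial^2G\to0$ as $\zeta\to1$. Set
\[
I_0=\int_0^1G\,\zeta^{-\frac13}(1-\zeta)\,d\zeta,\qquad I_1=\int_0^1G\,\zeta^{\frac23}(1-\zeta)\,d\zeta,\qquad I=\int_0^1G\,\zeta^{\frac23}\,d\zeta .
\]
Multiply \eqref{G} by $\zeta^{2/3}$, and then by $\zeta^{5/3}$, and integrate by parts. The boundary term is $3q(0)D=3E$, and the transpose of $\partial$ maps $\zeta^{\sigma-1}$ to $-3\sigma\zeta^{\sigma-1}+3(\sigma+1)\zeta^\sigma$. We find
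\begin{align*}
3E&=6\varepsilon^2I_0+240I_1-(120-10\varepsilon-6\varepsilon^2)I,\\
3E&=(120+80\varepsilon)I_1-(60+35\varepsilon-15\varepsilon^2)I .
\end{align*}
Eliminating $I$, we obtain
\begin{equation}\label{moment}
9(20-15\varepsilon+3\varepsilon^2)E=10\varepsilon^2\big[(208-48\varepsilon)I_1-(36+21\varepsilon-9\varepsilon^2)I_0\big].
\end{equation}
At $\gamma=1$, $B$ is a multiple of $Q$ and $G=(1-\zeta)^{2/3}$. In that case $I_1=I_0/5>0$, since $\zeta$ has mean $\frac15$ for the weight $\zeta^{-1/3}(1-\zeta)^{5/3}$. By dominated convergence, the bracket in \eqref{moment} has a positive limit as $\gamma\to1^-$. Thus $E$ has a double zero at $1$, and $D>0$ just below $1$.

Suppose that $D(\gamma)=0$ for some $\gamma\in[\frac56,1)$. Let $H=(1-\zeta)G'+\frac23G$. For $n\geq1$, its $n$-th Taylor coefficient is $g_1(n-\frac23)e_n(z_{n+1}-z_n)$, which is negative by \eqref{barrier}. Moreover $H\to\frac23D=0$ as $\zeta\to1$. Hence $H>0$ on $(0,1)$, which means that $(1-\zeta)^{-2/3}G$ increases from the value $1$. Chebyshev's inequality for the weight above gives $I_1\geq I_0/5>0$. The bracket in \eqref{moment} is then at least
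\[
\tfrac15I_0\,(28-153\varepsilon+45\varepsilon^2),
\]
which is positive for $\varepsilon\leq\frac16$. This contradicts $D(\gamma)=0$. Therefore $D>0$ on $[\frac56,1)$. In (iii), we have $\gamma\geq\sqrt3/2>\frac56$, so the proof of (iii) is complete.

\subsection{Counting the zeros. Proof of (i)}

By \eqref{ED}, \eqref{boundary} and \eqref{Eneg}, $E$ does not vanish on $\partial\Omega$ for $2<k\leq3$. By \eqref{infty}, its zeros in $\overline\Omega$ stay in a fixed compact set. So the number of zeros in $\Omega$, counted with multiplicity, is independent of $k\in(2,3]$. By \eqref{mkdv} and Hurwitz's theorem as $k\to2$, this number is at most three.

For $k=3$, two of these zeros are at $\gamma=1$. Nonreal zeros come in conjugate pairs, so there is none. \qed

\section{Appendix -- End of the proof of Lemma \ref{TRAJ}}

Assume (b), and choose $\rho(t)$ with $e(t,\rho(t))\to0$. For $J\subset\{1,\dots,n\}$ and $y\in\R^J$, let $P_{J,y}=\sum_{j\in J}Q_{d_j}(\cdot-y_j)$. The solitons have different decay rates, so $P_{J,y}$ determines $J$ and $y$.

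Fix $i$ and a sequence $t_m\to+\infty$. After extraction, all the differences $\rho_j(t_m)-\rho_l(t_m)$ converge in $[-\infty,+\infty]$. This splits the indices into clusters, within which the limits are finite. Solve \eqref{gkdv} with the limit profile of each cluster as initial data, translate these solutions back, and add them. By Lemma \ref{KATO} with $L=0$, the sum approximates $u(t_m+t)$ in $L^2$ for $t\in[0,1]$. Hence
\[
u(t_m+t,\cdot+\rho_i(t_m))\rightharpoonup v(t),
\]
where $v$ is a smooth solution, $v(0)=P_{J,y}$, and $J$ is the cluster of $i$.

By (b), $v(t)=P_{J(t),y(t)}$ for each $t\in[0,1]$. Since $v$ is continuous in $L^2$ and the solitons are positive, $y(t)$ stays bounded. So $J(t)=J$ for small $t$, and $y(t)\to y$ as $t\to0$. Let $P_j=Q_{d_j}(\cdot-y_j)$ for $j\in J$. The $P_j'$ are linearly independent and $v$ is $C^1$ in time, so $\partial_tv(0)$ lies in their span. The equation then gives, for some constants $\alpha_j$,
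\[
\Big(\sum_{j\in J}P_j\Big)^4-\sum_{j\in J}P_j^4=\sum_{j\in J}\alpha_jP_j .
\]

Let $P=P_l$ be the fastest of these solitons, and let $g$ be the sum of the others. Continue the identity to a neighborhood of the branch point of $P$ with real part $y_l$ and imaginary part $\pi/(3\sqrt{d_l})$. There, the other $P_j$ are holomorphic, $P^3$ is meromorphic, and one turn around the point multiplies $P$ by a primitive cube root of unity. The identity says that $6g^2P^2+(4g^3-\alpha_l)P$ is single-valued. This forces $g=0$.

Thus $J=\{i\}$ and $v(1)=Q_{d_i}(\cdot-d_i)$, so $\rho_i(t_m+1)-\rho_i(t_m)\to d_i$. Since the sequence was arbitrary, $\rho_i(t+1)-\rho_i(t)\to d_i$ as $t\to+\infty$. Therefore $\rho_i(m)/m\to d_i$ along the integers, for each $i$, and (a) holds. \qed

\end{document}
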